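# Highly connected graphs without large induced stars are Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $300r^2$-connected graph with no induced $K_{1,r+1}$ is Hamilton-connected. It was open, for every $r\ge3$, whether any connectivity depending only on $r$ forces a Hamilton cycle in such graphs. For line graphs of hypergraphs of rank $r$ we show that connectivity $200r$ suffices. This proves a conjecture of Gu, Lai and Song, with a bound of optimal order. For rank 3, the only previously solved case beyond graphs, we lower the bound from 52 to 40.

## 1. Introduction

Graphs are finite and simple, and multigraphs may have loops. A graph is *$H$-free* if it has no induced copy of $H$. It is *Hamilton-connected* if any two distinct vertices are the ends of a Hamilton path. On at least three vertices, this implies that it is Hamiltonian.

We write $c(G)$ for the number of components of $G$ and $\alpha(G)$ for its independence number. The graph is *$t$-tough* if $c(G-Z)\le\max\{1,|Z|/t\}$ for all $Z\subseteq V(G)$.

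Hypergraphs may have repeated hyperedges, and the *rank* is the largest size of a hyperedge. In the line graph of a hypergraph of rank at most $r$, every neighbourhood is a union of at most $r$ cliques. Such a line graph is therefore $K_{1,r+1}$-free.

### The problems and previous results

Sufficiently connected $K_{1,3}$-free graphs are Hamiltonian. Zhan [16] and Ryjáček [14] showed that connectivity 7 suffices. Kaiser and Vrána [10] improved this to connectivity 5 with minimum degree 6, and in [11] they treated the 3-connected, essentially 9-connected case.

For larger stars, Jackson and Wormald [8] asked in 1990 whether every $(r+1)$-connected $K_{1,r+1}$-free graph is Hamiltonian when $r\ge 3$. As noted in [12], even the following was unknown.

**Problem A.** For $r\ge 3$, is there a number $f(r)$ such that every $f(r)$-connected $K_{1,r+1}$-free graph is Hamiltonian?

Gu, Lai and Song [5] conjectured a special case.

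**Conjecture B.** For every $r\ge2$ there is a number $\phi(r)$ such that every $\phi(r)$-connected line graph of a rank $r$ hypergraph is Hamiltonian.

The best previous results that we know of both concern $r=3$.

* Ryjáček, Vrána and Wang [15] proved that 6-connected graphs that are both $K_{1,4}$-free and $(K_{1,4}+e)$-free are Hamiltonian.
* Kaiser and Vrána [12] proved that 52-connected line graphs of rank 3 hypergraphs are Hamiltonian. Their proof needs only connectivity 18 and minimum degree 52, and they note that connectivity 54 gives Hamilton-connectedness. See [13] for a recent account of rank 3.

Thus Problem A was open for all $r\ge3$, and Conjecture B for all $r\ge4$.

### New results

We settle both.

**Theorem 1.** For every $r\ge2$, every $300r^2$-connected $K_{1,r+1}$-free graph is Hamilton-connected.

**Theorem 2.**

(a) For every $r\geq 2$, every $200r$-connected line graph of a hypergraph of rank at most $r$ is Hamilton-connected.

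(b) Every 40-connected line graph of a hypergraph of rank at most 3 is Hamilton-connected.

**Theorem 3.** For every $r\ge2$ and $t>6$ there is $d$ such that every $t$-tough $K_{1,r+1}$-free graph of minimum degree at least $d$ is Hamilton-connected. In particular, every $(6r+1)$-connected $K_{1,r+1}$-free graph whose minimum degree is large enough in terms of $r$ is Hamilton-connected.

The connectivity bounds in Theorems 2(a) and 3 are optimal up to a constant factor. To see this, take $r-1$ copies of the hyperedge $\{1,\dots,r\}$ and many copies of each singleton. The line graph is $(r-1)$-connected, has arbitrarily large minimum degree, and is not Hamiltonian.

We do not obtain the exact value $r+1$ asked about in [8], or the value $\phi(r)=2r$ in the stronger form of the conjecture in [5]. Whether Theorem 1 holds with a linear bound also remains open.

A noncomplete $t$-tough graph has connectivity at least $2t$. Hence Theorem 1 proves Chvátal's toughness conjecture [3] within each class of $K_{1,r+1}$-free graphs, with toughness $150r^2$. It also gives a classification.

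**Corollary 4.** Let $H$ be a graph. There is $k$ such that all $k$-connected $H$-free graphs are Hamiltonian if and only if $H$ is an induced subgraph of a star.

*Proof.* Sufficiency follows from Theorem 1. For necessity, consider $K_{k,k+1}$ and the graph obtained from it by making the smaller side a clique. Both are $k$-connected and non-Hamiltonian, so both contain an induced $H$. By the first, $H$ is edgeless or complete bipartite. By the second, $H$ has no induced 4-cycle. ∎

### Method

Our argument resembles the skeletal method of Kaiser and Vrána [10, 11]. In both, one seeks two complementary spanning structures, one providing connectivity and the other correcting parities. An extremal choice yields either these structures or a sparse obstruction, and a counting or discharging argument excludes the obstruction. In [11] the two structures are encoded by a connected and anticonnected quasigraph, which is tied to hyperedges of size at most 3.

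Here they are two spanning trees on a family of well-connected vertex sets. Each tree edge is a small configuration in $G$, and the chosen configurations must not compete for vertices. The role of the Skeletal Lemma is played by Lemma 5, a matroid form of Haxell's theorem [7]. Results of that kind are known; see Aharoni and Berger [1], and Christoph, Knierim, Martinsson and Steiner [2]. We prove the exact form that we need. Hypergraph matching theorems were used earlier for Hamiltonicity by Kabela and Kaiser [9], in chordal graphs.

We use two standard facts.

**(F1)** *A $k$-connected $K_{1,r+1}$-free graph is $(k/r)$-tough.* If $G-Z$ is disconnected, each of its components has at least $k$ neighbours in $Z$, while each vertex of $Z$ has neighbours in at most $r$ components.

**(F2)** *For every set $T$ of an even number of nodes of a tree, some set of tree edges has odd degree exactly at $T$.* Pair up the nodes of $T$ and take the symmetric difference of the paths joining the pairs.

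## 2. A skeletal lemma for packings

Consider a matroid on a finite set $E$, with rank function $\operatorname{rk}$. Suppose that each $e\in E$ has a nonempty finite set $\Phi(e)$, called its *footprint*. A *packing* is an independent set whose members have pairwise disjoint footprints.

**Lemma 5.** Let $\nu$ be the maximum size of a packing. There are an integer $b\ge0$ and a set $X$ such that

1. $X$ is a union of $b$ sets, each of the form $\Phi(e)\cup\Phi(f)$ with $e,f\in E$ and $\Phi(e)\cap\Phi(f)\ne\emptyset$;
2. $\operatorname{rk}\{e\in E:\Phi(e)\cap X=\emptyset\}\le\nu-b$.

*Proof.* Consider tuples $(I;e_1,\dots,e_j)$, where $I$ is a packing of size $\nu$, $j\ge0$, and $e_1,\dots,e_j\in E$. Let $B_i$ be the set of members of $I$ whose footprints meet $\Phi(e_i)$. Put $I_0=I$, $X_0=\emptyset$, and
$$I_i=I_{i-1}\setminus B_i,\qquad X_i=X_{i-1}\cup\Phi(e_i)\cup\bigcup_{f\in B_i}\Phi(f).$$
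Call the tuple *admissible* if, for all $1\le i\le j$,
$$e_i\notin\operatorname{span}(I_{i-1})\quad\text{and}\quad\Phi(e_i)\cap X_{i-1}=\emptyset .$$
In an admissible tuple the $e_i$ are distinct and lie outside $I$, and the $B_i$ are pairwise disjoint. Admissible tuples exist (take $j=0$), and there are finitely many. Choose one whose signature
$$(|B_1|,\dots,|B_j|,\infty)$$
is lexicographically smallest.

We claim that every $B_i$ is nonempty. Suppose that $B_i=\emptyset$. Then the members of $I+e_i$ have disjoint footprints. By the definition of $\nu$, the set $I+e_i$ contains a circuit $C$, and $e_i\in C$. Since $e_i\notin\operatorname{span}(I_{i-1})$, this circuit meets $B_h$ for some $h<i$. Take the least such $h$, choose $f\in C\cap B_h$, and put $I'=I-f+e_i$. This is a packing of size $\nu$.

Consider the tuple $(I';e_1,\dots,e_h)$, and mark its associated sets with primes. The footprint of $e_i$ misses those of $e_1,\dots,e_h$. Hence
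$$B'_g=B_g\quad(1\le g<h),\qquad B'_h=B_h-f.$$
For $0\le g<h$ we have $X'_g=X_g$ and $I'_g=I_g-f+e_i$. Moreover $e_i,f\in C\subseteq I_g+e_i$, so $I'_g$ and $I_g$ have the same span. The new tuple is therefore admissible and has a smaller signature. This contradiction proves the claim.

Let $X=X_j$ and $b=\sum_i|B_i|$. By the claim, $X$ is the union of the $b$ sets $\Phi(e_i)\cup\Phi(f)$ with $f\in B_i$. If some $e\notin\operatorname{span}(I_j)$ had a footprint missing $X$, appending it would give an admissible tuple with a smaller signature. So the rank in statement 2 is at most $|I_j|=\nu-b$. ∎

## 3. Blocks

Let $s\ge4$ be even. A set $Q\subseteq V(G)$ with $|Q|\ge s$ is an *$s$-block* if, for every nonempty family $M$ of at most $s/2$ disjoint pairs of vertices of $Q$, the graph $G[Q]+M$ has a Hamilton cycle containing $M$. Here $G[Q]+M$ is obtained by making each pair of $M$ an edge, if it is not one already.

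Every clique with at least $s$ vertices is an $s$-block. To obtain more blocks we use a theorem of Häggkvist and Thomassen [6]: *in a $(k+1)$-connected graph, any $k\ge1$ pairwise disjoint edges lie on a common cycle.* The following known consequence uses the argument of Chvátal and Erdős [4].

**Lemma 6.** If $G[Q]$ is $s$-connected and $\alpha(G[Q])\le s/2$, then $Q$ is an $s$-block.

*Proof.* Given $M$, put $H=G[Q]+M$. Some cycle of $H$ contains $M$. Take a longest such cycle $C$, orient it, and write $a^+$ for the successor of $a$.

Suppose that $H-V(C)$ has a component $W$. Let $A$ be the set of vertices of $C$ with a neighbour in $W$, and let $A'=\{a\in A:aa^+\notin M\}$. For $a\in A'$ we have $a^+\notin A$, since otherwise $aa^+$ could be replaced by a path through $W$. As $C$ has an edge outside $M$, it follows that $A\ne V(C)$. So $A$ separates $H$, giving $|A|\ge s$ and $|A'|\ge s/2$.

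If $a,b\in A'$ are distinct, then $a^+b^+$ is not an edge. Otherwise we could replace $aa^+$ and $bb^+$ by $a^+b^+$ and an $a$–$b$ path through $W$. Hence $\{a^+:a\in A'\}$, together with one vertex of $W$, is an independent set of size greater than $s/2$. This is a contradiction. ∎

**Lemma 7.** A nonempty graph $H$ with no $s$-connected induced subgraph has at most $(2\alpha(H)-1)s$ vertices.

*Proof.* Use induction on $|V(H)|$. The case $|V(H)|\le s$ is clear. Otherwise, deleting fewer than $s$ vertices leaves the union of two nonempty induced subgraphs $H_1,H_2$ with no edges between them. Since $\alpha(H_1)+\alpha(H_2)\le\alpha(H)$,
$$|V(H)|\le(2\alpha(H_1)-1)s+(2\alpha(H_2)-1)s+s\le(2\alpha(H)-1)s.\qquad∎$$

Let $\mathcal Q$ be a family of disjoint $s$-blocks. A *connector* is a path with at least one edge whose ends lie in $\bigcup\mathcal Q$ and whose interior vertices do not. A family of connectors defines a multigraph on $\mathcal Q$, in which each connector joins the blocks containing its ends.

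**Lemma 8.** Let $\mathcal C$ be a nonempty family of vertex-disjoint connectors covering every vertex outside $\bigcup\mathcal Q$. Suppose that its multigraph is connected and that all its degrees are even and at most $s$. Then $G$ has a Hamilton cycle containing every member of $\mathcal C$.

*Proof.* An Euler tour orders and orients the connectors cyclically, so that the last vertex of each and the first vertex of the next lie in the same block. Join each such pair by an auxiliary edge. This gives a cycle containing all the connectors and meeting every block. (It may consist of two parallel edges.)

Process the blocks one at a time. When $Q$ is processed, its vertices on the current cycle are exactly the connector ends in $Q$, and each is incident with one auxiliary edge. Delete the auxiliary edges in $Q$. There remain between 1 and $s/2$ disjoint paths, each with two distinct ends in $Q$ and no other vertex in $Q$.

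Let $M$ consist of the pairs of ends of these paths. Take a Hamilton cycle of $G[Q]+M$ containing $M$, and replace each edge of $M$ by its path. The new cycle contains $Q$ and all these paths, and has no auxiliary edge in $Q$. After all blocks are processed, we have the required cycle. ∎

## 4. A general criterion

**Theorem 9.** Let $s\ge4$ be even, let $r,w,m$ be positive integers, and let $t,D>0$ satisfy
$$\frac{24}{s}+\frac2t\Big(12w+4+\frac{36wm}{D}\Big)+\frac{24rw}{D}\le1.\tag{1}$$
Let $G$ be a $t$-tough $K_{1,r+1}$-free graph. Let $\mathcal Q$ be a nonempty family of disjoint $s$-blocks, each of size at most $sw$, and put $L=V(G)\setminus\bigcup\mathcal Q$. Suppose that

(a) every vertex of $G$ has at most $m$ neighbours in $L$;

(b) every vertex of $L$ has at least $D+5w$ neighbours outside $L$.

Then $G$ is Hamilton-connected.

*Proof.* Fix distinct vertices $x,y$. We will find a Hamilton cycle of $G+xy$ through $xy$.

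Put $n=|\mathcal Q|$. Partition each block into exactly $s$ nonempty *cells*, each of size at most $w$. By (b), each vertex of $L$ has neighbours in at least six cells.

Partition $L$ into the minimum possible number $p$ of paths of $G[L]$, allowing one-vertex paths. Orient these paths, and let $P$ be their union. Each path has a *first tip*, located at its first vertex, and a *last tip*, located at its last vertex. These count as two tips even for a one-vertex path.

By the minimality of $p$, endvertices of different paths are nonadjacent. Since $G$ is $K_{1,r+1}$-free,
$$\text{at most $2r$ tips are located in the neighbourhood of any one vertex.}\tag{2}$$

**Step 1: anchors and links.**

An *anchor* for a tip located at $v$ is an edge $va$ with $a\notin L$, labelled by that tip. Its footprint has one element, the cell containing $a$.

A *link* consists of

* a connector with at most two interior vertices, called its *route*; and
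* a *spare vertex* $a(u,v)\in N_G(v)\setminus L$ for each ordered pair $(u,v)$ such that $u$ is an interior vertex of the route and $v$ is a neighbour of $u$ in $P$.

We require the two ends of the route and all the spare vertices to lie in pairwise different cells. The footprint of the link consists of these cells and the interior vertices of the route. It thus consists of at most six cells and at most two vertices of $L$. The spare vertices will repair $P$ when a route takes vertices from it.

We also fix one *special link* $\ell_0$ in $G+xy$. Its route is the edge $xy$, extended at each of $x,y$ that lies in $L$ by an edge of $G$ to a vertex outside $L$. Its spare vertices and footprint are defined as above. Each vertex of $L$ has neighbours in six cells, so the vertices to be chosen can be placed greedily in different cells. We allow one exception to the rule on cells: $x$ and $y$ may lie in the same cell. In that case the route is just $xy$, and there are no spare vertices.

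Let $E$ consist of all anchors, and of a red and a blue copy of every link in $G$, keeping only the objects whose footprints miss $\Phi(\ell_0)$. Regard each link as an edge on the node set $\mathcal Q$, joining the blocks that contain the ends of its route. Give $E$ the direct sum of three matroids:

* the graphic matroid of the red links;
* the graphic matroid of the blue links;
* the partition matroid that allows at most one anchor for each tip.

Every independent set has size at most $N=2(n-1)+2p$.

**Step 2: there is a packing of size $N$.**

Suppose not, and take $b$ and $X$ from Lemma 5. Put $X^*=X\cup\Phi(\ell_0)$ and $\beta=b+\frac12$. Call an object *available* if its footprint misses $X^*$. By Lemma 5,
$$\text{the available objects have rank at most } N-1-b<N-\beta.\tag{3}$$

The set $X^*$ consists of at most $12\beta$ cells and at most $4\beta$ vertices of $L$. Let $Y$ be the union of these cells, so that $|Y|\le12w\beta$.

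Call $v\in L$ *poor* if it has neighbours in at most five cells not belonging to $X^*$. By (b), a poor vertex has at least $D$ neighbours in $Y$. Double counting with (a) shows that there are at most
$$m|Y|/D\le12wm\beta/D$$
poor vertices. Double counting with (2) shows that at most
$$2r|Y|/D\le24rw\beta/D\tag{4}$$
tips are located at poor vertices. Every other tip has an available anchor.

Let $Z$ consist of the vertices of $Y$, the vertices of $L$ in $X^*$, the poor vertices, and the neighbours in $P$ of poor vertices. Then $Z\setminus L=Y$ and
$$|Z|\le\Big(12w+4+\frac{36wm}{D}\Big)\beta.\tag{5}$$

Let $\Gamma$ be the multigraph on $\mathcal Q$ formed by the available links.

*Claim. Two blocks that meet the same component of $G-Z$ lie in the same component of $\Gamma$.*

For each $u\notin Z$, define a vertex $h(u)\notin L\cup Y$ as follows. If $u\notin L$, put $h(u)=u$. If $u\in L$, then $u$ is not poor, and we let $h(u)$ be any neighbour of $u$ outside $L\cup Y$.

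Let $uv$ be an edge of $G-Z$ such that $h(u)$ and $h(v)$ lie in different blocks. After repetitions are removed, the sequence $h(u),u,v,h(v)$ is a connector with at most two interior vertices. Its ends lie in two different cells outside $X^*$. Its interior vertices lie outside $Z$, so they are not in $X^*$, and their neighbours in $P$ are not poor.

Each of these $P$-neighbours therefore has neighbours in at least six cells outside $X^*$. We can choose the at most four spare vertices greedily, each in a new such cell. This gives an available link between the blocks of $h(u)$ and $h(v)$. Applying this to the edges of a path in $G-Z$ proves the claim.

At most $12\beta/s$ blocks are contained in $Z$, since such a block has all of its $s$ cells in $X^*$. The claim and toughness give
$$c(\Gamma)\le\frac{12\beta}{s}+c(G-Z)\le\frac{12\beta}s+1+\frac{|Z|}t.\tag{6}$$
The available links of each colour have rank $n-c(\Gamma)$. By (4), (5), (6) and (1), the rank of the available objects is at least
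$$N-2\big(c(\Gamma)-1\big)-\frac{24rw\beta}D\ \ge\ N-\beta .$$
This contradicts (3).

Fix a packing of size $N$. It consists of a red spanning tree on $\mathcal Q$, a blue spanning tree on $\mathcal Q$, and one anchor for each tip. Add $\ell_0$ to it as an extra red link. All the chosen objects have pairwise disjoint footprints.

**Step 3: covering $L$ by connectors.**

Let $U_{\rm red}$ and $U_{\rm blue}$ be the sets of interior vertices of the chosen red and blue routes. They are disjoint subsets of $L$.

From $P$, delete the vertices of $U_{\rm red}$ and the outgoing edge, if any, of each vertex of $U_{\rm blue}$. Call the remaining oriented paths *segments*. They partition $L\setminus U_{\rm red}$, and each vertex of $U_{\rm blue}$ is the last vertex of its segment.

Attach each segment to vertices outside $L$ as follows.

* Let $v$ be its first vertex. If $v$ is first on its path of $P$, add the anchor of that first tip. Otherwise the predecessor $u$ of $v$ in $P$ lies in $U_{\rm red}\cup U_{\rm blue}$. Add the edge from $v$ to the spare vertex $a(u,v)$ of the chosen link through $u$.
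* Let $v$ be its last vertex. If $v\in U_{\rm blue}$, add nothing. If $v\notin U_{\rm blue}$ and $v$ is last on its path of $P$, add the anchor of that last tip. In the remaining case, the successor $u$ of $v$ in $P$ lies in $U_{\rm red}$, and we add the edge from $v$ to $a(u,v)$.

No anchor or spare vertex is used twice. Let $F_0$ be the union of the segments, these attaching edges, and the red routes. In $F_0$, the vertices of $U_{\rm blue}$ have degree 1, and all other vertices of $L$ have degree 2. Every vertex of $L$ is joined in $F_0$ to a vertex outside $L$, either along its red route or backwards along its segment.

Split the edges of each blue route alternately into two matchings, called its *halves*. For a one-edge route, one half is empty. Each half covers every interior vertex of the route, and each end of the route is covered by exactly one of the two halves.

No edge of a blue route lies in $F_0$. Indeed, the ends of the route are not used by $F_0$, and every edge of $P$ between two vertices of $U_{\rm blue}$ was deleted.

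Choose either half of each blue route, and add these halves to $F_0$ to obtain a graph $F$. For every such choice:

* every vertex of $L$ has degree 2 in $F$;
* every vertex outside $L$ has degree at most 1, because the footprints are disjoint;
* every component meeting $L$ contains a vertex outside $L$, and hence is not a cycle.

So the nontrivial components of $F$ are disjoint connectors in $G+xy$ that cover $L$. They include the red routes. Their multigraph on $\mathcal Q$ is therefore connected, and one of them contains $xy$.

**Step 4: correcting the parities.**

The degree of a block in this multigraph is the number of its vertices that have degree 1 in $F$. The number of blocks of odd degree is even. Exchanging the two halves of one blue route changes the parity at exactly the two blocks containing its ends. The blue links form a spanning tree, so by (F2) we can choose the halves to make all degrees even.

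Each cell contains at most one vertex of degree 1 in $F$, except that one cell may contain the two such vertices $x$ and $y$. Each block thus has degree at most $s+1$. Since the degree and $s$ are both even, the degree is at most $s$.

The members of $\mathcal Q$ are also $s$-blocks of $G+xy$. Lemma 8 now gives a Hamilton cycle of $G+xy$ through $xy$. Deleting $xy$ leaves a Hamilton $x$–$y$ path of $G$. ∎

## 5. Proofs of Theorems 1 and 2(a)

**Proof of Theorem 1.** Let $G$ be $300r^2$-connected and $K_{1,r+1}$-free. Put
$$s=24r,\quad w=2r,\quad m=48r^2,\quad D=240r^2,\quad t=300r.$$
By (F1), $G$ is $t$-tough. Let $\mathcal Q$ be a maximal family of disjoint $s$-blocks of size at most $sw=m$, and let $L$ be the set of uncovered vertices.

Any $m=2rs$ neighbours of a vertex induce a graph with independence number at most $r$. By Lemma 7 this graph has an $s$-connected induced subgraph. By Lemma 6 the vertex set of that subgraph is an $s$-block, and its size is at most $m$.

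Hence $\mathcal Q$ is nonempty, and by maximality every vertex has fewer than $m$ neighbours in $L$. Every vertex therefore has at least $252r^2\ge D+5w$ neighbours outside $L$. Since $r\ge2$, the left side of (1) is
$$\frac1r+\frac{2}{300r}\Big(24r+4+\frac{72r}{5}\Big)+\frac15=\frac{57}{125}+\frac{77}{75r}<0.97.$$
Theorem 9 applies. ∎

**Proof of Theorem 2(a).** We use only that $G$ is $200r$-connected and that every neighbourhood is a union of at most $r$ cliques. Put
$$s=48,\quad w=1,\quad m=47r,\quad D=150r,\quad t=200.$$
By (F1), $G$ is $t$-tough. Let $\mathcal Q$ be a maximal family of disjoint cliques of size 48, and let $L$ be the set of uncovered vertices.

Every vertex has at most $47r$ neighbours in $L$, and hence at least $153r\ge D+5$ neighbours outside $L$. In particular $\mathcal Q$ is nonempty. The left side of (1) is
$$\frac12+\frac1{100}\Big(16+\frac{36\cdot47}{150}\Big)+\frac{24}{150}=0.9328.$$
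Theorem 9 applies. ∎

## 6. Clique covers: proofs of Theorems 2(b) and 3

When cliques cover the whole graph, the footprints can be made smaller, which improves the constants. For a weight function $\omega$ on the vertices, write $\omega(Z)=\sum_{v\in Z}\omega(v)$.

**Proposition 10.** Let $Q_1,\dots,Q_n$ be nonempty, possibly overlapping, cliques covering $V(G)$. Call an edge *exposed* if no $Q_i$ contains both its ends. Suppose that $\omega:V(G)\to[0,\infty)$ satisfies

(i) $|\{i:Q_i\subseteq Z\}|+c(G-Z)\le1+\omega(Z)$ for every $Z\subseteq V(G)$;

(ii) $\omega(v)<1/4$ for every $v$, and $\omega(v)<1/6$ whenever $v$ is an end of an exposed edge.

Then $G$ is Hamilton-connected.

*Proof.* Fix distinct vertices $x,y$. In this proof, an *$ij$-link*, for $i\ne j$, is either a one-vertex path in $Q_i\cap Q_j$, or an exposed edge with one end in $Q_i$ and the other in $Q_j$. It carries the label $ij$, and we regard it as an edge on the node set $\{1,\dots,n\}$. Its footprint is its vertex set.

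Let $E$ consist of a red and a blue copy of every link that avoids $x$ and $y$. Give $E$ the direct sum of the two graphic matroids.

Suppose that the maximum size $\nu$ of a packing is less than $2(n-1)$. Take $b$ and $X$ from Lemma 5, and put $Z=X\cup\{x,y\}$. The union of two intersecting footprints is either a single vertex, or a set of at most three ends of exposed edges. By (ii) it has weight less than $1/2$, and so does $\{x,y\}$. Hence $\omega(Z)<(b+1)/2$.

Let $\Gamma$ be the multigraph of the links that avoid $Z$. For $v\notin Z$, the one-vertex links show that all indices $i$ with $v\in Q_i$ lie in a single component of $\Gamma$. Adjacent vertices of $G-Z$ give the same component, since they either share a clique $Q_i$ or form an exposed edge. By (i), it follows that $c(\Gamma)\le1+\omega(Z)$. The members of $E$ whose footprints miss $X$ therefore have rank
$$2(n-c(\Gamma))>2(n-1)-(b+1)\ge\nu-b,$$
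contradicting Lemma 5.

So there are a red and a blue spanning tree whose links are pairwise disjoint and avoid $x$ and $y$. Regard the pair $xy$ as an extra link, possibly a loop, from the index of a clique containing $x$ to the index of a clique containing $y$. By (F2), this link, the red tree and a suitable subset of the blue tree form a connected spanning multigraph with all degrees even.

An Euler tour arranges the vertices of these links in a cyclic order. Each passage through a node $i$ corresponds to a gap between two consecutive vertices, both in $Q_i$. Every node has such a gap. Insert each remaining vertex of $G$ into a gap belonging to a clique that contains it. Cutting the cyclic order at the extra link gives a Hamilton $x$–$y$ path. ∎

**Proof of Theorem 2(b).** Let $G$ be the 40-connected line graph of a hypergraph of rank at most 3. Call a vertex of the hypergraph *heavy* if it lies in at least 15 hyperedges, and *light* otherwise. For a heavy vertex $v$, let $Q_v$ be the clique of $G$ formed by the hyperedges containing $v$. A hyperedge with only light vertices would have at most $3\cdot13=39$ neighbours in $G$. So the cliques $Q_v$ cover $V(G)$.

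For a hyperedge $e$ with $i$ heavy and $j$ light vertices, put $\omega(e)=i/15+j/40$. Then $\omega(e)\le1/5$. The two ends of an exposed edge share a light vertex, so each has weight at most
$$\frac2{15}+\frac1{40}=\frac{19}{120}<\frac16.$$
Thus (ii) holds.

We verify (i) by discharging. Each hyperedge in $Z$ sends $1/15$ to each of its heavy vertices and $1/40$ to each of its light vertices. The total sent is $\omega(Z)$. A heavy vertex $v$ with $Q_v\subseteq Z$ receives at least 1.

For a component $W$ of $G-Z$, let $V_W$ be the union of its hyperedges. The sets $V_W$ are pairwise disjoint, and they contain no heavy vertex $v$ with $Q_v\subseteq Z$. If $G-Z$ has at least two components, then each $W$ has at least 40 neighbours in $Z$. All of these meet $V_W$, so $V_W$ receives at least 1 in total. If $G-Z$ has at most one component, the term 1 in (i) accounts for it.

This proves (i), and Proposition 10 applies. ∎

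The next statement needs no forbidden subgraph.

**Corollary 11.** Suppose that $1/q+1/t<1/6$. Every $t$-tough graph whose vertex set can be partitioned into cliques of size at least $q$ is Hamilton-connected.

*Proof.* A set $Z$ contains at most $|Z|/q$ of the cliques, and $c(G-Z)\le 1+|Z|/t$. Apply Proposition 10 with the constant weight $1/q+1/t$. ∎

**Proof of Theorem 3.** Choose an integer $q$ with $1/q+1/t<1/6$. By Ramsey's theorem there is $R$ such that every graph on $R$ vertices has a clique of size $q+1$ or an independent set of size $r+1$. Put $d=R+(q+1)^2R^2$. Let $G$ be $t$-tough and $K_{1,r+1}$-free, with minimum degree at least $d$. Any $R$ neighbours of a vertex then contain a clique of size $q+1$.

Take a maximal family $\mathcal Q$ of disjoint cliques of size $q+1$, and let $L$ be the set of uncovered vertices. Every vertex has fewer than $R$ neighbours in $L$.

Form a bipartite graph by joining $v\in L$ to $Q\in\mathcal Q$ whenever $v$ has a neighbour in $Q$. Each $Q$ has degree at most $(q+1)R$, and each $v$ has degree at least $(d-R)/(q+1)=(q+1)R^2$. So every $S\subseteq L$ has at least $R|S|$ neighbours in $\mathcal Q$. By Hall's theorem, we can assign $R$ adjacent cliques to each $v\in L$, with no clique assigned twice.

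For each $v\in L$, choose one neighbour of $v$ in each of its assigned cliques. These $R$ vertices contain a clique $K_v$ of size $q+1$. Remove the vertices of $K_v$ from their old cliques, and form the new clique $K_v\cup\{v\}$.

Each old clique loses at most one vertex. We have therefore partitioned $V(G)$ into cliques of size at least $q$, and Corollary 11 applies. The last assertion of the theorem follows from (F1), with $t=6+1/r$. ∎
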